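# On the passive tracer in a Gaussian flow with the Kolmogorov spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a criterion for the energy equality in a degenerate Kolmogorov equation with rough transport coefficients. It is applied to a passive tracer in a periodic,Ouch-free setting: a Gaussian, Markovian velocity field whose eddy diffusivity is bounded by Richardson's 4/3 law. This class contains the field with the Kolmogorov spectrum. We prove that the law of the tracer, conditioned on the field, converges in probability when the ultraviolet cutoff and the molecular diffusivity are removed, and that the limit does not depend on how they are removed. The same holds for any divergence-free field of Hölder exponent above 1/3, once an arbitrarily weak large-scale random stirring is added. In the homogeneous case the limiting Lagrangian observation process is Markov and exponentially ergodic. The limiting tracer satisfies the strong law of large numbers and a nondegenerate central limit theorem.

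## 1. Introduction

The passive tracer model describes a particle carried by a random velocity field,
$$\dot X_t=V(t,X_t).\tag{1.1}$$
In its standard Gaussian version, $V$ is stationary and periodic in space. Its $k$th Fourier mode is an Ornstein–Uhlenbeck process with covariance $\mathcal E(k)$ and mixing rate $\gamma(k)$. Komorowski, Peszat and Szarek [17] used their lower bound criterion for e-processes to show that the field seen from the particle is ergodic and that $X_t/t$ has a deterministic limit. Their fields are twice differentiable in space, and their mixing hypothesis forces $\gamma(k)$ to grow at least linearly.

The field that motivates the model has neither property. If
$$\operatorname{Tr}\mathcal E(k)\asymp|k|^{-d-2\alpha},\qquad\gamma(k)\asymp|k|^{z},\tag{1.2}$$
with $\alpha<1$, then the spatial Hölder exponent of $V$ is $\alpha$. Kolmogorov's theory of turbulence prescribes $\alpha=1/3$ and $z=2/3$. Solutions of (1.1) are then not expected to be unique, and the first question is what the tracer is. One can smooth the field, add a molecular diffusivity, or do both, and then remove the regularization. The picture of *spontaneous stochasticity* [1, 5, 9] predicts that each realization of the field selects a probability measure on its integral curves, the same one for all these procedures.

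For incompressible fields that are white in time, such a selection is known; see Le Jan and Raimond [18] and also [9]. For deterministic fields it can fail at every Hölder exponent below one [6]. For Gaussian fields correlated in time, the prediction has been studied heuristically [5] and numerically [19]. The closest rigorous results we know are those of Fannjiang, Komorowski and Peszat [10] and of Komorowski and Peszat [16]. They identify the law of the tracer *averaged over the field* in a certain range of $(\alpha,z)$. The Kolmogorov point lies on the boundary of the range of [16] and was left open there.

In this paper we prove the selection, *conditionally on the field*, whenever $2\alpha+z\ge4/3$, and so at the Kolmogorov point; see Theorem 2. The constants in (1.2) are arbitrary, and a smoother compressible component is allowed. The field may also contain any deterministic divergence-free part of Hölder exponent above $1/3$.

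The proof rests on a general result, Theorem 1. We make no attempt to show that a transported scalar is regular, since it is expected to dissipate anomalously. We study its two-point function given the present state of the field. This function is differentiable in the Gaussian variables. Off the diagonal, the large eddies convert that regularity into $1/3$ of a derivative in space. A Gaussian integration by parts shows that the velocity behaves as if it had $2/3$ of a derivative. Together these are exactly enough to make the energy flux to small scales vanish.

The tools have well-known origins. Identifying a flow of kernels through its two-point motion is the idea of [18]. The flux is written as by Constantin, E and Titi [7], in the tradition of DiPerna and Lions [8]. The integration by parts is the usual $H_{-1}$ bound [15]. The gain of $1/3$ is Hörmander's [13], and our commutator argument is modelled on Bouchut's [2]. The same exponent is the threshold for weak uniqueness of degenerate stochastic equations with Hölder drift, studied by different methods in [3, 4]. Those results require an exponent strictly above $1/3$ and do not concern conditional laws.

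Once the tracer is defined, the questions of [17] can be asked about it. Theorems 3 and 4 answer them, with estimates that are uniform in the regularization. In particular, the Stokes drift and the effective diffusivity of the regularized tracers converge.

## 2. Main results

Let $\mu$ be the standard Gaussian product measure on $\Xi=\mathbb R^{\mathbb N}$. Given numbers $\gamma_j\ge\gamma_*>0$, put
$$\partial_j=\frac{\partial}{\partial\xi_j},\qquad L=\sum_j\gamma_j(\partial_j^2-\xi_j\partial_j),\qquad Df=(\gamma_j^{1/2}\partial_jf)_j .$$
We consider functions of $(t,p,\xi)\in\mathbb R\times\mathbb T^n\times\Xi$. The symbols $\nabla$ and $\operatorname{div}$ act on $p$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ refer to $L^2(dt\,dp\,d\mu)$.

A *test function* is a polynomial in finitely many $\xi_j$ with coefficients in $C_c^\infty(\mathbb R\times\mathbb T^n)$. Let $\mathcal W$ be the completion of the test functions in the norm
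$$\|f\|_1^2=\|f\|^2+\|Df\|^2,$$
and let $\mathcal W'$ be its dual. The same notation is used for functions of fewer variables.

For a formal series $\Theta=\sum_ja_j(p)\xi_j$, set $[\Theta]^2=\sup_p\sum_j|a_j(p)|^2/\gamma_j$. If $[\Theta]<\infty$ and $f\in\mathcal W$, Gaussian integration by parts defines $\Theta f\in\mathcal W'$:
$$\langle\Theta f,g\rangle:=\sum_j\langle a_j,f\partial_jg+g\partial_jf\rangle,\qquad|\langle\Theta f,g\rangle|\le[\Theta]\big(\|f\|\|Dg\|+\|Df\|\|g\|\big).\tag{2.1}$$
If $\sup_p\sum_j|a_j|^2<\infty$, then $\Theta f$ is the ordinary product and $\|\Theta f\|\le C\|f\|_1$.

Section 3 is devoted to the following criterion.

**Theorem 1.** *Let $\mathbf u=\mathbf b+\mathbf V$, where $\mathbf V=\sum_j\xi_j\boldsymbol\sigma_j(p)$ and the $\boldsymbol\sigma_j$ are smooth vector fields with $\sup_p\sum_j|\boldsymbol\sigma_j(p)|^2<\infty$. Assume that:*

1. *$[\mathbf V(\cdot+h)-\mathbf V]\le C|h|^{2/3}$ for all $h$;*
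2. *$\sum_j\gamma_j^{-1}\|\operatorname{div}\boldsymbol\sigma_j\|_\infty^2<\infty$;*
3. *$\mathbf b(t,p)$ is measurable, divergence free and bounded in $C^\beta(\mathbb T^n)$ uniformly in $t$, for some $\beta>1/3$;*
4. *the vectors $\boldsymbol\sigma_j(p)$ span $\mathbb R^n$ at each point of a compact set $\Gamma$.*

*If $f\in\mathcal W$ vanishes for $p\notin\Gamma$ and $G:=\partial_tf+\operatorname{div}(\mathbf uf)$ belongs to $\mathcal W'$, then*
$$\langle G,f\rangle=\tfrac12\langle(\operatorname{div}\mathbf V)f,f\rangle .\tag{2.2}$$

We turn to the tracer. Let $d\ge2$, and let $V$ be a real centered Gaussian field on $\mathbb R\times\mathbb T^d$ with
$$\mathbb E[V(t,x)\otimes V(s,y)]=\sum_{k\in\mathbb Z^d\setminus\{0\}}e^{-\gamma(k)|t-s|}\,\mathcal E(k)\,e^{ik\cdot(x-y)} .$$
Here $\mathcal E(k)=\overline{\mathcal E(-k)}$ is a nonnegative Hermitian matrix and $\gamma(k)=\gamma(-k)\ge\gamma_*>0$. We always suppose that $\sum_k(|k|+\gamma(k))^a\operatorname{Tr}\mathcal E(k)<\infty$ for some $a>0$, so that $V$ is continuous.

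Diagonalizing each $\mathcal E(k)$ and taking real and imaginary parts, we write
$$V(t,x)=\sum_j\xi_j(t)\sigma_j(x).$$
The $\sigma_j\neq0$ are plane waves with wave vectors $\pm k_j$. The $\xi_j(t)$ are independent stationary Ornstein–Uhlenbeck processes of unit variance and rates $\gamma_j=\gamma(k_j)$. Thus $\xi(t)$ has generator $L$ and law $\mu$. Our hypotheses are the following.

**(R)** $\sum_k\gamma(k)^{-1}\operatorname{Tr}\mathcal E(k)\,(1-\cos k\cdot h)\le C|h|^{4/3}$ for all $h$.

**(C)** $\sum_k\gamma(k)^{-1}\,k\cdot\mathcal E(k)k<\infty$.

**(N)** For $x\neq y$, the Gaussian vector $(V(0,x),V(0,y))\in\mathbb R^{2d}$ is nondegenerate.

**Remark 1.** Up to a factor 2, the sum in (R) is the time integral of the autocorrelation of $V(t,h)-V(t,0)$. So (R) is Richardson's law, read as an upper bound. For the spectrum (1.2) it holds exactly when $2\alpha+z\ge4/3$. Condition (C) is void for incompressible fields. Both (R) and (C) follow from the hypotheses of [17].

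Condition (N) holds if the range of every $\mathcal E(k)$ contains $k^\perp$. Indeed, if $a\cdot V(0,x)+a'\cdot V(0,y)=0$, then the Fourier coefficients of $a\delta_x+a'\delta_y$ at $k\ne0$ are parallel to $k$. This measure is therefore curl free, which forces $a=a'=0$. The equations involved are polynomial in $a$, $a'$, $\cos(x_i-y_i)$ and $\sin(x_i-y_i)$. By Hilbert's basis theorem, it is enough to impose the range condition for $|k|\le k_0(d)$.

Let $b(t,x)$ be a deterministic, continuous, divergence-free field. We suppose that it is bounded in $C^\beta(\mathbb T^d)$ on bounded time intervals, for some $\beta>1/3$. Put $u=b+V$, and fix a probability density $\rho_0$ on $\mathbb T^d$.

**Definition.** A *regularization* is a pair $\varepsilon=(\varrho,\kappa)$, where $\varrho$ is a symmetric probability measure on $\mathbb T^d$ and $\kappa\ge0$. We require that $\kappa>0$ or that $\varrho$ has a smooth density. Its size is $|\varepsilon|=\kappa+\int|x|\varrho(dx)$. We write $u^\varepsilon=\varrho*u$. For a fixed realization of $V$, let $Q^\varepsilon$ be the law on $C([0,\infty);\mathbb T^d)$ of the solution of
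$$dX_t=u^\varepsilon(t,X_t)\,dt+\sqrt{2\kappa}\,dB_t,\qquad X_0\sim\rho_0 .\tag{2.3}$$

Pure molecular diffusion ($\varrho=\delta_0$) and pure smoothing ($\kappa=0$) are both included. Our main result is proved in Section 4.

**Theorem 2.** *Assume (R), (C) and (N).*

1. *There is a random probability measure $Q$, measurable with respect to $V$, such that $Q^\varepsilon\to Q$ weakly, in probability, as $|\varepsilon|\to0$. Almost surely, $Q$ is concentrated on the solutions of $\dot X_t=u(t,X_t)$.*
2. *Suppose that $\operatorname{div}V=0$. Let $U^\varepsilon_{s,t}$ be the solution operator on $L^2(\mathbb T^d)$ of $\partial_t\theta+u^\varepsilon\cdot\nabla\theta=\kappa\Delta\theta$. Then $U^\varepsilon_{s,t}$ converges in probability, in the weak operator topology, to a doubly stochastic operator $U_{s,t}$. For $r\le s\le t$ we have $U_{s,t}U_{r,s}=U_{r,t}$ almost surely.*

We call the process with law $\mathbb P(dV)\,Q(dX)$ the *canonical tracer*.

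**Remark 2.** By Remark 1, $V$ may consist of finitely many modes of arbitrarily small amplitude. The lack of selection found in [6] therefore disappears, for every $\beta>1/3$, under a small smooth random perturbation. By conditioning, $b$ may also be random and independent of $V$. Taking for $b$ the high modes of a Gaussian field, we cover the isotropic incompressible spectra (1.2) with $\alpha>1/3$ and any $z\ge0$.

**Remark 3.** We do not prove that $Q$ charges more than one curve issued from a given point. This is expected at the Kolmogorov point, and it is the reason for starting from a density. With $\kappa=0$ and a fixed starting point, $Q^\varepsilon$ is a point mass, and any limit in probability would be one too. We also leave open the range $\alpha\le1/3$, $2\alpha+z<4/3$. Some bound on compressibility is natural, because for compressible white-in-time fields the limit may depend on the regularization [9].

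Now let $b=0$. The *Lagrangian observation process* is $Z_t=V(t,X_t+\cdot)$. We identify a field with its coordinates $\xi\in\Xi$, and write $w(\xi)=\sum_j\xi_j\sigma_j(0)$ for its value at the origin. By homogeneity, $Z_0$ has law $\mu$, and the joint law of $Z$ and $X-X_0$ does not depend on $\rho_0$. For regularized tracers it is also the law obtained from a fixed starting point. The last two results are proved in Sections 5 and 6.

**Theorem 3.** *Assume (R), (C), (N) and $b=0$. The Lagrangian observation process of the canonical tracer is Markov, with a transition semigroup $(P_t)$ of bounded operators on $L^2(\mu)$. It has exactly one invariant probability measure that is absolutely continuous with respect to $\mu$. Its density $\rho_*$ lies in $L^2(\mu)$, and for some $C,c>0$,*
$$\|P_t^*\rho-\langle\rho,1\rangle\rho_*\|\le Ce^{-ct}\|\rho\|,\qquad\rho\in L^2(\mu).\tag{2.4}$$

**Theorem 4.** *Under the same assumptions, lift the canonical tracer to $\mathbb R^d$ and put $v_*=\int w\rho_*\,d\mu$. Then $X_t/t\to v_*$ almost surely, and $(X_t-tv_*)/\sqrt t$ converges in law to $N(0,\Sigma)$, with $\Sigma$ positive definite. Each regularized tracer with $|\varepsilon|\le1$ has an asymptotic drift $v^\varepsilon$ and covariance $\Sigma^\varepsilon$, and $(v^\varepsilon,\Sigma^\varepsilon)\to(v_*,\Sigma)$ as $|\varepsilon|\to0$.*

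## 3. Proof of Theorem 1

We may suppose that $\beta<1$. Constants may depend on $\mathbf u$, $\Gamma$, $\|f\|_1$ and $\|G\|_{\mathcal W'}$, but not on the small parameter $r$.

### 3.1. Some auxiliary results

Let $K$ be a smooth even probability density supported in the unit ball, and let $K_r=r^{-n}K(\cdot/r)$. Convolving in $p$, set
$$g=K_r*f,\qquad\mathbf u_r=K_r*\mathbf u,\qquad\mathbf V_r=K_r*\mathbf V,\qquad\mathbf b_r=K_r*\mathbf b .$$
Define the moduli of continuity
$$m(r)=\sup_{|h|\le2r}\|f(\cdot+h)-f\|,\qquad m_1(r)=\sup_{|h|\le2r}\|f(\cdot+h)-f\|_1 .$$
Both are bounded and tend to zero with $r$. Since $\int\nabla K_r=0$, we have
$$\|\nabla g\|\le Cm(r)/r,\qquad\|\nabla g\|_1\le Cm_1(r)/r,\qquad\|\nabla^ig\|_1\le C_ir^{-i},\tag{3.1}$$
$$[\mathbf V_r]+[\operatorname{div}\mathbf V_r]\le C,\qquad[\nabla\mathbf V_r]\le Cr^{-1/3},\qquad\|\nabla\mathbf b_r\|_\infty\le Cr^{-2/3}.\tag{3.2}$$
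The function $g$ satisfies
$$\partial_tg+\operatorname{div}(\mathbf u_rg)=K_r*G-\operatorname{div}\tau_r,\qquad\tau_r:=K_r*(\mathbf uf)-\mathbf u_rg .\tag{3.3}$$

**Lemma 1.** *For every vector-valued $\phi\in\mathcal W$,*
$$|\langle\tau_r,\phi\rangle|\le Cr^{2/3}\big(m_1(r)\|\phi\|+m(r)\|\phi\|_1\big)+Cr^\beta m(r)\|\phi\| .$$

*Proof.* We have
$$\tau_r(p)=\frac12\iint K_r(h)K_r(h')\big(\mathbf u(p-h)-\mathbf u(p-h')\big)\big(f(p-h)-f(p-h')\big)\,dh\,dh'.$$
Apply (2.1) and hypothesis 1 to the increment of $\mathbf V$, and hypothesis 3 to that of $\mathbf b$. ∎

We would like to use the identity $[\partial_j,\xi_j]=I$, but $f$ has only one derivative in $\xi_j$. The next lemma supplies a bounded substitute for $\partial_j$.

**Lemma 2.** *Fix $j$ and put $S=\partial_j\exp\{r^{2/3}(\partial_j^2-\xi_j\partial_j)\}$. Then $S\xi_j-\xi_jS=I+E$, and for $\psi\in\mathcal W$,*
$$\|S\psi\|+\|S^*\psi\|\le C_j\|\psi\|_1,\qquad\|S\psi\|_1+\|S^*\psi\|_1\le C_jr^{-1/3}\|\psi\|_1,\qquad\|E\psi\|\le C_jr^{1/3}\|\psi\|_1 .$$

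*Proof.* Let $s=r^{2/3}$, and let $h_\ell$ be the normalized Hermite polynomials in $\xi_j$. Then $Sh_\ell=\sqrt\ell\,e^{-s\ell}h_{\ell-1}$. In the basis of Hermite products, $\|\cdot\|_1^2$ is diagonal with weights $1+\sum_i\gamma_i\ell_i$. This gives the first two bounds.

From $\xi_jh_\ell=\sqrt{\ell+1}\,h_{\ell+1}+\sqrt\ell\,h_{\ell-1}$ we get
$$Eh_\ell=\big((\ell+1)e^{-s(\ell+1)}-\ell e^{-s\ell}-1\big)h_\ell+\sqrt{\ell(\ell-1)}\,e^{-s(\ell-1)}(1-e^{-s})h_{\ell-2}.$$
Both coefficients are bounded by $C\min\{1,s(\ell+1)\}\le C\sqrt{s(\ell+1)}$. This gives the third bound. ∎

Let $\mathcal N$ be the space of functions $\psi$ such that $\nabla^i\psi\in\mathcal W$ and $\partial_t\nabla^i\psi\in\mathcal W'$ for all $i\ge0$. For fixed $r$, multiplication by $\mathbf u_r$ or by any of its derivatives maps $\mathcal W$ into $L^2$. Hence (3.3) shows that $g\in\mathcal N$. The space $\mathcal N$ is preserved by $S$, by $S^*$, and by differentiation along smooth vector fields on $\mathbb T^n$.

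The operator $\mathcal A=\partial_t+\mathbf u_r\cdot\nabla$ maps $\mathcal N$ into $\mathcal W'$. Integration by parts, justified in $t$ by mollification, gives
$$\langle\mathcal A\psi,\psi'\rangle+\langle\mathcal A\psi',\psi\rangle=-\langle(\operatorname{div}\mathbf V_r)\psi,\psi'\rangle,\qquad\psi,\psi'\in\mathcal N.\tag{3.4}$$

### 3.2. Regularity in space

**Proposition 1.** *We have $m(r)\le Cr^{1/3}$.*

*Proof.* By hypothesis 4 and compactness, there are a finite set $J$ and $r_0\in(0,1)$ such that for $r\le r_0$,
$$\|\nabla g\|^2\le C\sum_{j\in J}\|(K_r*\boldsymbol\sigma_j)\cdot\nabla g\|^2.\tag{3.5}$$
Fix $j\in J$. Write $\boldsymbol\sigma=K_r*\boldsymbol\sigma_j$ and $Y=\boldsymbol\sigma\cdot\nabla$. The derivatives of $\boldsymbol\sigma$ are bounded uniformly in $r$.

The operator $S$ commutes with every term of $\mathcal A$ except $\xi_jY$. Hence $S\mathcal Ag-\mathcal ASg=(I+E)Yg$. Pair this with $Yg$ and apply (3.4) to $Sg$ and $Yg$:
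$$\|Yg\|^2+\langle EYg,Yg\rangle=\langle\mathcal Ag,S^*Yg\rangle+\langle\mathcal AYg,Sg\rangle+\langle(\operatorname{div}\mathbf V_r)Yg,Sg\rangle .$$
Commuting $\mathcal A$ with $Y$ in the middle term on the right, we arrive at
$$\|Yg\|^2=\langle\mathcal Ag,\phi\rangle+\langle\mathbf w\cdot\nabla g,Sg\rangle-\langle EYg,Yg\rangle,\tag{3.6}$$
where
$$\phi=S^*Yg-\operatorname{div}(\boldsymbol\sigma\,Sg),\qquad\mathbf w=\mathbf u_r\cdot\nabla\boldsymbol\sigma-\boldsymbol\sigma\cdot\nabla\mathbf u_r+(\operatorname{div}\mathbf V_r)\boldsymbol\sigma .$$

We estimate the three terms in turn, writing $m=m(r)$. By (3.1) and Lemma 2,
$$\|\phi\|_1\le Cr^{-4/3},\qquad\|\nabla\phi\|\le Cr^{-2},\qquad\|\nabla\phi\|_1\le Cr^{-7/3}.$$
By (3.3), $\mathcal Ag=K_r*G-(\operatorname{div}\mathbf V_r)g-\operatorname{div}\tau_r$. The first two summands are bounded in $\mathcal W'$. Lemma 1 therefore gives
$$|\langle\mathcal Ag,\phi\rangle|\le Cr^{-4/3}+Cr^{2/3}(r^{-2}+mr^{-7/3})+Cr^{1/3}mr^{-2}.$$

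By (3.2), the Gaussian part of $\mathbf w$ satisfies $[\,\cdot\,]\le Cr^{-1/3}$, and its deterministic part is bounded by $Cr^{-2/3}$. So by (2.1),
$$|\langle\mathbf w\cdot\nabla g,Sg\rangle|\le Cr^{-1/3}\big(\|\nabla g\|_1\|Sg\|+\|\nabla g\|\|Sg\|_1\big)+Cr^{-2/3}\|\nabla g\|\|Sg\| .$$
Finally, $|\langle EYg,Yg\rangle|\le Cr^{1/3}\|\nabla g\|_1\|\nabla g\|$.

Each of the three bounds is at most $C(r^{-4/3}+mr^{-5/3})$. With (3.5), this yields
$$r^2\|\nabla g\|^2\le C\big(r^{2/3}+r^{1/3}m(r)\big).$$
Let $\hat f(\ell)$ denote the Fourier coefficients of $f$ in $p$. For $|\ell|\le1/r$, the multiplier of $K_r$ is at least $\cos1$. Therefore
$$\sum_{1/(2r)<|\ell|\le1/r}\|\hat f(\ell)\|^2\le C\big(r^{2/3}+r^{1/3}m(r)\big),\qquad r\le r_0.\tag{3.7}$$

Suppose that $m(r)\le Ar^s$ for all $r\le r_0$, with $0\le s\le1/3$. Put $s'=(s+1/3)/2$, so that $s'\in[1/6,1/3]$. The right side of (3.7) is then at most $C(1+A)r^{2s'}$. Since
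$$m(r)^2\le C\sum_\ell\min\{1,|\ell|r\}^2\|\hat f(\ell)\|^2,$$
summation over dyadic blocks gives $m(r)\le C(1+A)^{1/2}r^{s'}$, with $C$ independent of $A$ and $s$.

Start from $s=0$ and iterate. The exponents tend to $1/3$, and the constants $A_{i+1}=C(1+A_i)^{1/2}$ remain bounded. ∎

### 3.3. The energy equality

Pair (3.3) with $g$ and use (3.4):
$$\tfrac12\langle(\operatorname{div}\mathbf V_r)g,g\rangle=\langle K_r*G,g\rangle+\langle\tau_r,\nabla g\rangle .$$
By Lemma 1, (3.1) and Proposition 1,
$$|\langle\tau_r,\nabla g\rangle|\le Cr^{-1/3}m(r)m_1(r)+Cr^{\beta-1}m(r)^2\le C\big(m_1(r)+r^{\beta-1/3}\big)\longrightarrow0 .$$
Moreover, $g\to f$ in $\mathcal W$ and $K_r*G\to G$ in $\mathcal W'$. Hypothesis 2 and dominated convergence give $[\operatorname{div}\mathbf V_r-\operatorname{div}\mathbf V]\to0$. Letting $r\to0$ proves (2.2). ∎

## 4. Proof of Theorem 2

Call a regularization *polynomial* if $\varrho$ has a density that is a trigonometric polynomial. It suffices to treat these. Indeed, if $\varrho$ is replaced by its Fejér means, the corresponding laws converge to $Q^\varepsilon$ for every realization. For smooth $\varrho$ this holds because the drifts converge in $C^1$, and for $\kappa>0$ it follows from Girsanov's theorem. A diagonal argument then gives the general case.

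For later use we also allow the regularization to change at finitely many deterministic times. Its size is then the largest of the sizes. This makes no difference in what follows.

**Step I.** We introduce the two-point function. Fix $T>0$ and a real smooth function $c$ on $[0,T]\times\mathbb T^d$. Put
$$\Phi(X)=\exp\int_0^Tc(t,X_t)\,dt,\qquad Y^\varepsilon=\int\Phi\,dQ^\varepsilon .$$
Given two polynomial regularizations $\varepsilon,\varepsilon'$, let $X,X'$ solve the respective equations (2.3), with the same field and independent Brownian motions. For $p=(x,y)\in\mathbb T^{2d}$, write
$$\mathbf c(t,p)=c(t,x)+c(t,y),\qquad\tilde{\mathbf u}(t,p)=(u^\varepsilon(t,x),u^{\varepsilon'}(t,y)),\qquad\mathbf u(t,p)=(u(t,x),u(t,y)),$$
regarding the fields as functions of $\xi$. Define
$$\tilde F(t,p,\xi)=\mathbb E\Big[\exp\int_t^T\mathbf c(s,X_s,X'_s)\,ds\ \Big|\ (X_t,X'_t)=p,\ \xi(t)=\xi\Big].$$
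Then $0\le\tilde F\le e^{2T\|c\|_\infty}$, and
$$\mathbb E[Y^\varepsilon Y^{\varepsilon'}]=\langle\tilde F(0),\rho_0\otimes\rho_0\rangle.\tag{4.1}$$

Only finitely many $\xi_j$ are involved, and the drift is smooth in $p$ and affine in $\xi$. Hence $\tilde F$ is smooth in $(p,\xi)$, with derivatives of order $e^{C|\xi|}$. It solves
$$\partial_t\tilde F+\tilde{\mathbf u}\cdot\nabla\tilde F+L\tilde F+(\kappa\Delta_x+\kappa'\Delta_y)\tilde F+\mathbf c\tilde F=0,\qquad\tilde F(T)=1.\tag{4.2}$$
Since $|\hat\varrho(k)|\le1$, condition (C) bounds $[\operatorname{div}\tilde{\mathbf u}]$ uniformly. Multiplying (4.2) by $\tilde F$ and using (2.1), we get
$$-\frac d{dt}\|\tilde F(t)\|^2\le-\|D\tilde F(t)\|^2+C\|\tilde F(t)\|^2 .$$
Thus $\int_0^T\|D\tilde F(t)\|^2dt\le C$, uniformly in $\varepsilon$ and $\varepsilon'$.

**Step II.** We pass to the limit. Along any sequence with $|\varepsilon|,|\varepsilon'|\to0$, a subsequence of $\tilde F\mathbf 1_{[0,T]}$ converges weakly in $\mathcal W$ to a bounded function. Also $\tilde{\mathbf u}\to\mathbf u$ in $L^4(\mu)$, uniformly in $(t,p)$. By (C) and dominated convergence, $[\operatorname{div}\tilde{\mathbf u}-\operatorname{div}\mathbf u]\to0$.

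So every limit point $F$ satisfies, for test functions $\phi$ supported in $t>0$,
$$\int_0^T\Big(\langle F,-\partial_t\phi-\mathbf u\cdot\nabla\phi+L\phi+\mathbf c\phi\rangle-\langle(\operatorname{div}\mathbf u)F,\phi\rangle\Big)dt+\langle1,\phi(T)\rangle=0.\tag{4.3}$$

**Step III.** We show that the limit point is unique. Let $F$ now denote the difference of two of them. It is bounded, belongs to $\mathcal W$, and vanishes for $t>T$. By (4.3), on $t>0$,
$$\partial_tF+\operatorname{div}(\mathbf uF)=(\operatorname{div}\mathbf u)F-LF-\mathbf cF .$$

We apply Theorem 1 with $n=2d$ and $\boldsymbol\sigma_j(p)=(\sigma_j(x),\sigma_j(y))$, setting the deterministic part to zero outside $[0,T]$. Hypotheses 1 and 2 follow from (R) and (C). By (N), hypothesis 4 holds on each compact set disjoint from the diagonal.

Choose a smooth function $\chi(p)\in[0,1]$ that vanishes for $|x-y|\le\delta$, equals $1$ for $|x-y|\ge2\delta$, and satisfies $|\nabla\chi|\le C/\delta$. For $\vartheta\in C_c^\infty(0,\infty)$, the function $f=\vartheta(t)\chi(p)F$ satisfies
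$$\partial_tf+\operatorname{div}(\mathbf uf)=(\operatorname{div}\mathbf u)f-Lf-\mathbf cf+\vartheta'\chi F+\vartheta F\,\mathbf u\cdot\nabla\chi\in\mathcal W'.$$
Therefore (2.2) gives
$$\langle\vartheta\vartheta'\chi^2,F^2\rangle=-\|Df\|^2-\tfrac12\langle(\operatorname{div}\mathbf u)f,f\rangle+\langle\mathbf cf,f\rangle-\langle\vartheta^2\chi\,\mathbf u\cdot\nabla\chi,F^2\rangle .$$

By (2.1), the first three terms on the right add up to at most $C_0\|f\|^2$, where $C_0$ does not depend on $\vartheta$ or $\delta$. The last term is $O(\delta^{d-1})$, because $F$ is bounded and $\sup_{t,p}\int|\mathbf u|\,d\mu<\infty$. Letting $\delta\to0$, we obtain
$$\int_0^T\vartheta\vartheta'\,\|F(t)\|^2dt\le C_0\int_0^T\vartheta^2\,\|F(t)\|^2dt .$$
Take $\vartheta=e^{(C_0+1)t}\vartheta_0$, with $\vartheta_0\ge0$ nondecreasing on $(0,T]$. Then $\vartheta F=0$, and hence $F=0$.

**Step IV.** We prove part 1. For a time-independent test function $\psi$, equation (4.2) and Step I bound the derivative of $t\mapsto\langle\tilde F(t),\psi\rangle$ in $L^2(0,T)$. These functions are equicontinuous and have a unique weak limit, so they converge uniformly. In particular, $\langle\tilde F(0),\psi\rangle$ has a limit as $|\varepsilon|,|\varepsilon'|\to0$.

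Since $\tilde F$ is uniformly bounded, the same is true for $\psi=\rho_0\otimes\rho_0$. By (4.1), $\mathbb E[Y^\varepsilon Y^{\varepsilon'}]$ has a limit. Hence $\mathbb E(Y^\varepsilon-Y^{\varepsilon'})^2\to0$, and $Y^\varepsilon$ converges in $L^2(\mathbb P)$.

Choose a countable family of functionals $\Phi$ that is closed under multiplication and separates paths. It determines probability measures on the path space. For each realization, the family $\{Q^\varepsilon:|\varepsilon|\le1\}$ is tight, since $|u^\varepsilon(t,x)|\le\|u(t)\|_\infty$.

Any sequence with $|\varepsilon|\to0$ has a subsequence along which all the countably many $Y^\varepsilon$ converge almost surely. Along it, $Q^\varepsilon$ converges weakly almost surely. The limit $Q$ is determined by the limits of the $Y^\varepsilon$, so it does not depend on the sequence. Finally, $u^\varepsilon\to u$ locally uniformly and $\kappa\to0$, so $Q$ is concentrated on integral curves of $u$.

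**Step V.** We prove part 2. When $\operatorname{div}u=0$, the operator $U^\varepsilon_{s,t}$ is a doubly stochastic contraction. It maps the density of $X_s$ to that of $X_t$. Part 1, started at time $s$, and linearity give its convergence.

Now use $\varepsilon$ on $[r,s)$ and $\varepsilon'$ on $[s,t]$. Then $U^{\varepsilon'}_{s,t}U^{\varepsilon}_{r,s}\to U_{r,t}$ as $|\varepsilon|,|\varepsilon'|\to0$. If we let first $|\varepsilon'|\to0$ and then $|\varepsilon|\to0$, the limit is $U_{s,t}U_{r,s}$. ∎

## 5. Ergodicity of the canonical Lagrangian process

From now on $b=0$. Until the proof of Theorem 3, we fix a polynomial regularization with $|\varepsilon|\le1$ and write $P_t$ for the semigroup of its observation process. *No constant in this section depends on $\varepsilon$.*

Translations of the field rotate pairs of coordinates $\xi_j$. They preserve $\mu$ and commute with $L$. Let $\mathcal T=(\mathcal T_1,\dots,\mathcal T_d)$ be their generators, and put $w^\varepsilon=\sum_j\hat\varrho(k_j)\xi_j\sigma_j(0)$. The generator of $P_t$ and its adjoint are
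$$\mathcal L=L+w^\varepsilon\cdot\mathcal T+\kappa\,\mathcal T\cdot\mathcal T,\qquad\mathcal L^*=L-w^\varepsilon\cdot\mathcal T-\Theta+\kappa\,\mathcal T\cdot\mathcal T,$$
where $\Theta=\sum_j\hat\varrho(k_j)\xi_j\operatorname{div}\sigma_j(0)$. By (C), $[\Theta]\le C$.

We compute with smooth functions of finitely many coordinates whose derivatives are of order $e^{C|\xi|}$. This class is dense and is preserved by $P_t$ and $P_t^*$. By (2.1), both $f_t=P_tf$ and $f_t=P_t^*f$ satisfy
$$\frac d{dt}\|f_t\|^2\le-\|Df_t\|^2+C\|f_t\|^2.\tag{5.1}$$

**Lemma 3.** *We have $\|P_t^*\rho\|\le e^{-t}\|\rho\|+C_1\|\rho\|_{L^1}$ for all $\rho\in L^2(\mu)$.*

*Proof.* The logarithmic Sobolev inequality [11] and Jensen's inequality give
$$\|\rho\|^2\log\big(\|\rho\|^2/\|\rho\|_{L^1}^2\big)\le2\gamma_*^{-1}\|D\rho\|^2 .$$
Hence $\|D\rho\|^2\ge A\|\rho\|^2-C_A\|\rho\|_{L^1}^2$ for every $A>0$. Insert this in (5.1), and use that $P_t^*$ contracts $L^1(\mu)$. ∎

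The next lemma is a lower bound of Doeblin type. Its proof follows Nash [21].

**Lemma 4.** *For each $\delta\in(0,1)$ there is $t_\delta\in(0,1]$ with the following property. For every $M$ there is $\eta>0$ such that $\langle\rho,P_{t_\delta}\mathbf 1_A\rangle\ge\eta$ whenever $\mu(A)\ge\delta$ and $\rho$ is a probability density with $\|\rho\|\le M$.*

*Proof.* Let $f$ be in the above class, with $0<\inf f\le f\le1$ and $\int f\,d\mu\ge\delta/2$. Put $f_t=P_tf$. Then
$$\Big|\frac d{dt}\int f_t\,d\mu\Big|=|\langle\Theta,f_t\rangle|\le C\|Df_t\| .$$
By (5.1), $\int_0^1\|Df_t\|^2dt\le C$. So $\int f_t\,d\mu\ge\delta/4$ on some interval $[0,t_\delta]$, and there $\mu(f_t\ge\delta/8)\ge\delta/8$.

Let $H(t)=\int\log f_t\,d\mu$. By (2.1) and the Gaussian Poincaré inequality,
$$H'\ge\|D\log f_t\|^2-\langle\Theta,\log f_t\rangle\ge\tfrac12\|D\log f_t\|^2-C\ge\frac{\gamma_*\delta}{16}\Big(\log\frac\delta8-H\Big)_+^2-C .$$
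It follows that $H(t_\delta)\ge-C_\delta$, whatever the value of $H(0)$.

By approximation and Fatou's lemma, the same bound holds for $f=\mathbf 1_A$. For small $\eta$, the set $\{P_{t_\delta}\mathbf 1_A<2\eta\}$ therefore has $\mu$-measure at most $1/(4M^2)$. Its mass under $\rho\,d\mu$ is then at most $1/2$. ∎

**Proposition 2.** *There is a probability density $\rho_*^\varepsilon$, with $\|\rho_*^\varepsilon\|\le C$, such that (2.4) holds with $\rho_*^\varepsilon$ in place of $\rho_*$.*

*Proof.* We argue as in Harris's theorem [12]. Let $P=P_{t_{1/2}}$ and $q=e^{-t_{1/2}}$. Choose $M$ so that $q':=q+C_1/M<1$. Let $\eta$ be given by Lemma 4 for $\delta=1/2$ and the bound $2M$. Put
$$N(\rho)=\|\rho\|_{L^1}+a\|\rho\|,\qquad a=\eta/(2C_1).$$
Suppose that $\langle\rho,1\rangle=0$, and normalize $\|\rho\|_{L^1}=2$, so that $\rho_\pm$ are probability densities.

First let $\|\rho\|\le2M$. With $A=\{P^*\rho>0\}$, we have
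$$\|P^*\rho\|_{L^1}=2\langle\rho,P\mathbf 1_A\rangle=-2\langle\rho,P\mathbf 1_{A^c}\rangle .$$
One of $A$ and $A^c$ has measure at least $1/2$. Lemma 4, applied to $\rho_-$ or $\rho_+$ respectively, gives $\|P^*\rho\|_{L^1}\le(1-\eta)\|\rho\|_{L^1}$. With Lemma 3,
$$N(P^*\rho)\le(1-\eta/2)\|\rho\|_{L^1}+aq\|\rho\| .$$

If instead $\|\rho\|>2M$, Lemma 3 gives $\|P^*\rho\|\le q'\|\rho\|$. So $N(P^*\rho)\le N(\rho)-a(1-q')\|\rho\|$.

Since $N$ is equivalent to $\|\cdot\|$, the operator $P^*$ is in both cases a strict contraction for $N$ on functions of mean zero. Thus $\|P_t^*\rho\|\le Ce^{-ct}\|\rho\|$ for such functions. Take $\rho_*^\varepsilon=\lim_{t\to\infty}P_t^*1$. ∎

*Proof of Theorem 3.* We now write $P_t^\varepsilon$ for the regularized semigroups. Let $f_0,\dots,f_\ell$ be bounded continuous functions of finitely many coordinates, and let $0=t_0<t_1<\dots<t_\ell$. Using the regularization $\varepsilon_i$ on $[t_{i-1},t_i)$, we have
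$$\mathbb E\prod_{i=0}^\ell f_i(Z_{t_i})=\big\langle f_0,\,P^{\varepsilon_1}_{t_1}f_1P^{\varepsilon_2}_{t_2-t_1}f_2\cdots P^{\varepsilon_\ell}_{t_\ell-t_{\ell-1}}f_\ell\big\rangle .\tag{5.2}$$
For each realization of $V$, the product on the left is a continuous functional of $X$. By Theorem 2, the left side converges to its canonical counterpart as $\max_i|\varepsilon_i|\to0$.

The case $\ell=1$ and (5.1) show that $P_t^\varepsilon$ converges weakly to a bounded Markov operator $P_t$. Taking the limits in (5.2) one at a time, we obtain (5.2) for the canonical process and the operators $P_t$. This proves the Markov and semigroup properties.

By Proposition 2, $\|(P_t^\varepsilon)^*1-\rho_*^\varepsilon\|\le Ce^{-ct}$ uniformly in $\varepsilon$. Hence $\rho_*^\varepsilon$ converges weakly to a density $\rho_*$, and (2.4) passes to the weak limit. In particular, $\rho_*$ is invariant. As $P_t^*$ contracts $L^1(\mu)$, estimate (2.4) implies that $P_t^*\rho\to\rho_*$ in $L^1(\mu)$ for every probability density $\rho$. This gives uniqueness. ∎

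## 6. Proof of Theorem 4

Write $\bar X_t=X_t-X_0$. We use Nagaev's spectral method [20], with constants uniform in the regularization.

**Step I.** We expand the Laplace transform of $\bar X_t$. For a polynomial regularization and $\zeta\in\mathbb C^d$ with $|\zeta|\le1$, put
$$P_t^{\varepsilon,\zeta}f=\mathbb E\big[e^{\zeta\cdot\bar X_t}f(Z_t)\mid Z_0\big].$$
The generator of this semigroup is $\mathcal L$ with $\mathcal T$ replaced by $\mathcal T+\zeta$. We have $[w^\varepsilon]\le C$ and $\operatorname{Re}\langle(\mathcal T+\zeta)\cdot(\mathcal T+\zeta)f,f\rangle\le\|f\|^2$. So (5.1) remains valid, and $\|P_t^{\varepsilon,\zeta}\|\le e^{Ct}$.

These operators are holomorphic in $\zeta$. By Cauchy's estimate, $\|P_t^{\varepsilon,\zeta}-P^\varepsilon_t\|\le Ce^{Ct}|\zeta|$ for $|\zeta|\le1/2$.

By Proposition 2, there is a fixed $t_1$ such that $P^\varepsilon_{t_1}$ is the sum of a uniformly bounded rank-one projection and an operator of norm at most $1/4$, the two having zero product in either order. Perturbation theory for a simple isolated eigenvalue [14] now gives $\zeta_0>0$ such that
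$$\mathbb Ee^{\zeta\cdot\bar X_t}=e^{t\Lambda^\varepsilon(\zeta)}\big(a^\varepsilon(\zeta)+O(e^{-ct})\big),\qquad|\zeta|<\zeta_0 .\tag{6.1}$$
Here $\Lambda^\varepsilon$ and $a^\varepsilon$ are holomorphic and bounded, with $\Lambda^\varepsilon(0)=0$, $a^\varepsilon(0)=1$ and $|a^\varepsilon|\ge1/2$. All bounds are uniform in $\varepsilon$.

**Step II.** We deduce the limit theorems. The bound $\|P_t^{\varepsilon,\zeta}\|\le e^{Ct}$ gives uniform integrability. By Montel's theorem, (6.1) therefore passes to every weak limit of the laws of $\bar X$. So it holds for arbitrary regularizations and, with some $\Lambda$ and $a$, for the canonical tracer. Since (6.1) determines $\Lambda$, we have $\Lambda^\varepsilon\to\Lambda$ locally uniformly.

Put $v^\varepsilon=\nabla\Lambda^\varepsilon(0)$ and $\Sigma^\varepsilon=\nabla^2\Lambda^\varepsilon(0)$. These converge to $\nabla\Lambda(0)$ and $\Sigma:=\nabla^2\Lambda(0)$. Differentiation of (6.1) gives, uniformly in $\varepsilon$,
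$$\mathbb E\bar X_t=tv^\varepsilon+O(1),\qquad\operatorname{Cov}\bar X_t=t\Sigma^\varepsilon+O(1),\tag{6.2}$$
and likewise for the canonical tracer. For the latter, $\frac d{dt}\mathbb E\bar X_t=\int w\,P_t^*1\,d\mu$, so $\nabla\Lambda(0)=v_*$. In the same way, $v^\varepsilon=\int w^\varepsilon\rho_*^\varepsilon\,d\mu$ for polynomial $\varepsilon$.

Taking $\zeta=i\theta/\sqrt t$ in (6.1) gives the central limit theorem. Small real $\zeta$ show that $\mathbb P(|\bar X_t-tv_*|>\delta t)$ decays exponentially for each $\delta>0$. The strong law follows along the integers by the Borel–Cantelli lemma. It extends to all times because $\sup_{[\ell,\ell+1]\times\mathbb T^d}|V|=o(\ell)$ almost surely.

**Step III.** We show that $\Sigma$ is positive definite. Fix a unit vector $e$. For polynomial $\varepsilon$, let $\chi_\tau$ be the function $\int_0^\tau P^\varepsilon_s(e\cdot w^\varepsilon)\,ds$ minus its $\mu$-mean. By Proposition 2,
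$$\|\chi_\tau\|\le C,\qquad\|\mathcal L\chi_\tau-e\cdot(v^\varepsilon-w^\varepsilon)\|\le Ce^{-c\tau}.\tag{6.3}$$
Pairing $\mathcal L\chi_\tau$ with $\chi_\tau$ and using (2.1) gives $\|D\chi_\tau\|\le C$.

The conditional expectation of $e\cdot\bar X_t$ given the past up to time $s$ is $e\cdot\bar X_s+\chi_{t-s}(Z_s)$, up to a deterministic term. By Itô's formula,
$$\operatorname{Var}(e\cdot\bar X_t)\ge2\int_0^t\!\!\int|D\chi_{t-s}|^2\,(P_s^\varepsilon)^*1\,d\mu\,ds .$$

Suppose that $e\cdot\Sigma e=0$. By (6.2), we can then choose sequences with $|\varepsilon|\to0$, $s\to\infty$ and $\tau\to\infty$ along which
$$\int|D\chi_\tau|^2\,(P_s^\varepsilon)^*1\,d\mu\to0 .$$
By Lemmas 3 and 4, every set of $\mu$-measure at least $\delta$ has mass at least $\eta(\delta)>0$ under $(P_s^\varepsilon)^*1\,d\mu$, for $s\ge1$. Hence $|D\chi_\tau|\to0$ in $\mu$-measure. Since $\chi_\tau$ has mean zero and is bounded in $\mathcal W$, it tends to zero weakly in $\mathcal W$.

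Now $w^\varepsilon\to w$ in $L^4(\mu)$, and $\Theta$ converges in the norm $[\,\cdot\,]$. Thus $\langle\mathcal L\chi_\tau,\psi\rangle\to0$ for every polynomial $\psi$. By (6.3), $e\cdot w=e\cdot v_*$ almost surely, which contradicts (N). ∎
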